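\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\n}{\mathbf n}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\pp}{\partial}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title[De Giorgi's conjecture: all strict cones and all scales]
{Counterexamples to De Giorgi's conjecture for all strict cones and at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC\subset\R^{N-1}$ be a nonflat, strictly minimizing and strictly stable
hypercone with an isolated singularity. We construct an entire minimal graph
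$\Gamma\subset\R^N$ with tangent cone $\cC\times\R$ at infinity and, for
\emph{every} $\alpha>0$, a bounded solution of $\Delta u+(1-u^2)u=0$ which is
strictly increasing in the last variable and whose transition layer is
asymptotic to $\alpha^{-1}\Gamma$. Del Pino, Kowalczyk and Wei obtained such
solutions for the Simons cone and small $\alpha$. No symmetry of the cone is
assumed here.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We are concerned with bounded solutions of the Allen--Cahn equation
\begin{equation}\label{ac}
\Delta u+(1-u^2)u=0\quad\text{in }\R^N .
\end{equation}
After a change of scale, \eqref{ac} is the Euler--Lagrange equation of
\begin{equation}\label{energy}
\int\frac{\ve^2}2|\nabla v|^2+\frac14(1-v^2)^2 .
\end{equation}
As $\ve\to0$, the level sets of minimizers of \eqref{energy} approach
area-minimizing hypersurfaces \cite{Mo,CC}. Monotone solutions thus correspond
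to minimal graphs, and the counterpart of Bernstein's problem is the following
statement \cite{DG}.

\medskip
\emph{De Giorgi's Conjecture: If $N\le8$, a bounded solution of \eqref{ac}
which has a positive derivative in some direction depends on only one
Euclidean variable.}
\medskip

It was proved by Ghoussoub and Gui \cite{GG} for $N=2$, and by Ambrosio and
Cabr\'e \cite{AC} for $N=3$. Savin \cite{Sa} proved it for $N\le8$ when $u$ tends
to $\pm1$ in the direction of monotonicity. The case $N=4$ is settled in the
recent preprints \cite{CFFFS,LLW}, and a proof of the whole conjecture is
announced in \cite{OAI}.

For $N\ge9$ the conclusion is false. Bombieri, De Giorgi and Giusti \cite{BDG}
found an entire, nonaffine solution of
\begin{equation}\label{mse}
\nabla\cdot\Big(\frac{\nabla F}{\sqrt{1+|\nabla F|^2}}\Big)=0
\quad\text{in }\R^{N-1},
\end{equation}
whose graph $\Gamma$ is asymptotic to the cylinder over the Simons cone. Del
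Pino, Kowalczyk and Wei \cite{DKW} showed that, for all sufficiently small
$\alpha>0$, the dilation $\Gamma_\alpha=\alpha^{-1}\Gamma$ carries the
transition layer of a monotone solution of \eqref{ac}.

The other counterexamples known to us come from global minimizers in one
dimension less. Jerison and Monneau \cite{JM} showed that a nontrivial minimizer
which is even in each variable yields monotone solutions. Liu, Wang and Wei
\cite{LWW}, using the solutions of Pacard and Wei \cite{PW} as barriers,
produced such minimizers for the Lawson cones. Lee and Sarnataro \cite{LS} have
now proved that the saddle solution is one of them. This approach is not
perturbative, but it relies on symmetry and does not attach the solutions to a
given minimal graph. On the geometric side, Simon \cite{Si89} constructed entire
minimal graphs asymptotic to cylinders over strictly minimizing isoparametric
cones.

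In this paper we remove both the symmetry and the smallness of $\alpha$. Let
$\cC\subset\R^{N-1}$ be a nonflat area-minimizing hypercone, smooth away from
the origin. We call $\cC$ \emph{strict} if the following two conditions hold.
\begin{itemize}
\item It is strictly minimizing in the sense of Hardt and Simon \cite{HS}: for
some $c>0$ and all small $t>0$, every integral current which has the same
boundary as $\cC\cap B_1$ and avoids $B_t$ has mass at least
$|\cC\cap B_1|+ct^{N-2}$.
\item It is strictly stable: for some $c>0$ we have
$\int_\cC|\nabla\xi|^2-|A|^2\xi^2\ge c\int_\cC|x|^{-2}\xi^2$ for all
$\xi\in C_c^\infty(\cC\setminus\{0\})$.
\end{itemize}
Our main result is the following.

\begin{theorem}\label{main}
Let $\cC\subset\R^{N-1}$ be any strict cone. There is a solution $F$ of
\eqref{mse}, with $F(0)=0$, whose graph $\Gamma$ has tangent cone $\cC\times\R$
at infinity and has the following property. Let $t_\alpha$ be the signed
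distance to $\Gamma_\alpha=\alpha^{-1}\Gamma$, positive above it. For
\textbf{every} $\alpha>0$ there is a solution $u_\alpha$ of \eqref{ac} with
\[
|u_\alpha|<1,\qquad u_\alpha(0)=0,\qquad\pp_Nu_\alpha>0\quad\text{in }\R^N,
\]
\begin{equation}\label{asym}
u_\alpha(X)-\tanh\big(t_\alpha(X)/\sqrt2\big)\to0\quad\text{as }|X|\to\infty .
\end{equation}
For each $\bar\alpha$ there is $C$ such that, for $0<\alpha\le\bar\alpha$,
\begin{equation}\label{unif}
\big|u_\alpha-\tanh(t_\alpha/\sqrt2)\big|\le C\alpha,\qquad
1-|u_\alpha|\le Ce^{-|t_\alpha|}\quad\text{in }\R^N .
\end{equation}
The $u_\alpha$ are global minimizers, and no two of them are congruent.
\end{theorem}

For the Simons cone and small $\alpha$ this gives the main theorem of
\cite{DKW}. Large values of $\alpha$ appear to be new even for that cone. Every
area-minimizing isoparametric cone is strict (see \cite[Section~6]{Guo}), so the
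theorem covers all of them, including the inhomogeneous ones. For cones which
are not isoparametric, the existence of $\Gamma$ itself is new to our knowledge.
New regular minimizing cones are constructed in \cite{Zh}; we have not examined
which of them are strict.

The theorem provides one graph for each cone. We do not prove that every entire
minimal graph occurs, and we do not identify $\Gamma$ with the graphs of
\cite{BDG,Si89}.

The proof uses barriers instead of a Lyapunov--Schmidt reduction, and several
ingredients come from earlier work. The expansion in Fermi coordinates extends
those of \cite{DKW,PW}. Kamburov \cite{Ka} built sub- and supersolutions near
the graph of \cite{BDG} for a free boundary version of the problem. Taking the
Hardt--Simon leaves as approximate level sets goes back to \cite{BDG,Si89}.
Gluing them to a Jacobi field of $\cC\times\R$ in doubly weighted spaces is the
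idea of Sz\'ekelyhidi's construction of singular hypersurfaces \cite{Sz}; see
also del Pino and Wei \cite{DW} for the fractional perimeter. We use the sliding
method of \cite{BN}. The two main new steps are Proposition~\ref{approx}, which
corrects the glued hypersurface until barriers are available for an arbitrary
strict cone, and Proposition~\ref{apriori}. The latter requires barriers only
near infinity, where curvatures are small whatever the value of $\alpha$.

\section{Preliminaries and plan of the proof}

We write $n=N-1$, $X=(x,y)\in\R^n\times\R$ and $\jx=(1+|x|^2)^{1/2}$. We fix a
smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$
on $[2,\infty)$. For a hypersurface with unit normal $\nu$ we put
$H=\operatorname{div}\nu$ and $J=\Delta+|A|^2$. If a minimal hypersurface moves
with normal speed $W$, then $H$ changes at the rate $-JW$. Graphs over $\R^n$
are oriented by the \emph{downward} normal.

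\subsection{The cone and its foliation}
Let $\Lambda$ be the link of $\cC$, which is connected, and let $\rho=|p|$ for
$p\in\cC$. Let $\vp>0$ be the first eigenfunction of
$\Delta_\Lambda+|A_\Lambda|^2$. Then
\begin{equation}\label{ind}
J_\cC(\rho^{-b}\vp)=-(b-\gamma)(\bar\gamma-b)\rho^{-b-2}\vp,\qquad
\gamma+\bar\gamma=n-3,
\end{equation}
where $\gamma\bar\gamma$ is the eigenvalue of $\vp$. Strict stability means that
the roots are real and distinct, $\gamma<\bar\gamma$. Simons' inequality
\cite{Sim} gives $\gamma\bar\gamma\ge n-2$, and therefore $\gamma>1$.

The cone divides $\R^n$ into two open cones $\Omega_\pm$, and we let $\nu_\cC$
point into $\Omega_+$. We use the following result of Hardt and Simon
\cite[Theorems 2.1 and 3.2]{HS}, in the form recalled in \cite[Section~2]{Niu}.
There are smooth, properly embedded, minimal hypersurfaces
$\Sigma_\pm\subset\Omega_\pm$ whose dilations foliate $\Omega_\pm$, with
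$\pm x\cdot\nu>0$. After a dilation, $\Sigma_\pm$ is, outside a compact set, the
normal graph over $\cC\cap\{\rho\ge A_0\}$ of
\begin{equation}\label{HS}
\pm\rho^{-\gamma}\vp+k_\pm,\qquad
|\nabla^jk_\pm|\le C_j\rho^{-\gamma-\kappa-j},\qquad\kappa>0 .
\end{equation}
The bounds for higher derivatives follow from elliptic regularity. This is the
only place where strict minimality is used.

We transfer $\rho$, $\vp$ and $\nu_\cC$ to the graphical part of $\Sigma_\pm$.
Increasing $A_0$, we extend $\rho$ to a positive function on $\Sigma_\pm$, and
$\nu_\cC$ to a unit vector field $\n$ with $\n\cdot\nu\ge\frac12$. We put
$J_\pm w=J_{\Sigma_\pm}(w\,\n\cdot\nu)$.

Let $\theta=1/(1+\gamma)<\frac12$. We fix $\sigma>0$ with
$16\sigma\le\min\{\kappa,\theta,\bar\gamma-\gamma\}$ and replace $\kappa$ by
$16\sigma$. We also fix
\[
\beta=\gamma+4\sigma,\qquad d=\theta\sigma,\qquad
\text{an integer }K\ge\gamma+5 .
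\]

\subsection{Minimizers}
We work with $\ve=\alpha$ and $v(X)=u(X/\ve)$, so that \eqref{ac} becomes
\begin{equation}\label{ace}
\ve^2\Delta v+f(v)=0,\qquad f(v)=v-v^3 .
\end{equation}
We fix an arbitrary $\bar\ve\ge1$. Constants may depend on $\bar\ve$, but not on
$\ve\in[0,\bar\ve]$. Three known facts will be needed.

\smallskip
(F1) \cite{Mo,CC}. Let $\ve_i\to0$, and let $|v_i|\le1$ be local minimizers of
\eqref{energy} in domains which exhaust $\R^N$. Then a subsequence converges in
$L^1_{\rm loc}$ to $1_G-1_{G^c}$, where $G$ is an open set of locally least
perimeter, possibly empty or equal to $\R^N$. The convergence is locally uniform
away from $\pp G$.

\smallskip
(F2) If $G\subset\Omega_-\times\R$ has locally least perimeter and $0\in\pp G$,
then $\cC\times\R\subset\pp G$. Indeed, by Simon's strict maximum principle
\cite{Si87}, the regular parts of two nested minimizing boundaries meet whenever
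the boundaries do. Hopf's maximum principle then applies along the connected set
$(\cC\setminus\{0\})\times\R$.

\smallskip
(F3) If $v$ solves \eqref{ace} and $\frac34\le|v|\le1$ in $B(X,r)$, then
$1-|v(X)|\le Ce^{-r/\ve}$. This follows by comparison from
$\ve^2\Delta(1-|v|)\ge\frac{21}{16}(1-|v|)$.

\subsection{Plan of the proof}
In \S3 we define a perturbation $H_\ve$ of the mean curvature, and show that a
hypersurface on which $H_\ve$ has a sign produces a barrier for \eqref{ace}.
With the linear theory of \S4, we construct in \S5 a graph over the exterior of
a ball on which $H_\ve=O(|x|^{-\gamma-2-3\sigma})$. This error is small enough to
be absorbed by positive supersolutions of the Jacobi operator. In \S6 we solve
Dirichlet problems in large cylinders and trap their solutions between exterior
barriers. In \S7 we obtain $\Gamma$ by letting $\ve\to0$, and finish the proof.

\section{Barriers in Fermi coordinates}

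Let $S$ be a graph over $\R^n$ or over $\{|x|>r/2\}$. In the second case all
statements refer to points with $|x|\ge r$. We say that $S$ has \emph{bounded
geometry} if, for each $X\in S$, the set $S\cap B(X,c\jx)$ is a single graph of
small slope over $T_XS$, and $|\nabla^jA|\le C\jx^{-1-j}$ for $j\le K+2$. A
function on $S$ has \emph{weight} $j$ if it is a universal linear combination of
complete contractions of tensors $\nabla^{i_1}A\otimes\dots\otimes\nabla^{i_k}A$
with $\sum(i_l+1)=j$.

Let $z$ be the signed distance to $S$, positive below $S$, and set
\[
g(s)=-\tanh(s/\sqrt2),\qquad\eta=\ve/\jx,\qquad\delta=\eta^K .
\]

\begin{lemma}\label{fermi}
There are functions $P_j$ of weight $j$ such that the following holds with
\[
H_\ve=H+\sum_{j=3}^K\ve^{j-1}P_j .
\]
To each $S$ of bounded geometry one can associate a smooth function $U_S$,
defined where $\eta\le\eta_0$, in a way that commutes with vertical
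translations. It equals $1$ above and $-1$ below the layer
$|z|\le2\sqrt{\ve\jx}$, and it has these properties.
\begin{enumerate}
\item[(a)] $|U_S-g(z/\ve)|\le C\eta^2$ and $|U_S|\le1+\delta/4$.
\item[(b)] If $\ve H_\ve\ge\eta^{K-1}$ on $S$, then $U_S+\delta$ and
$U_S+2\delta$ are strict supersolutions of \eqref{ace}. If
$\ve H_\ve\le-\eta^{K-1}$, then $U_S-\delta$ and $U_S-2\delta$ are strict
subsolutions.
\item[(c)] Let $S_t$, $0\le t\le1$, be a smooth family with uniformly bounded
geometry. Suppose that in $B(X,c\jx)$ its normal speed satisfies $W>0$ and
$|\nabla^jW|\le CW\jx^{-j}$ for $j\le K+1$. Then
$U_{S_0}(X)\le U_{S_1}(X)+\delta/4$.
\end{enumerate}
The number $\eta_0>0$ depends only on the constants in the hypotheses.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the class of functions of $s\in\R$ all of whose derivatives
are $O((1+|s|)^me^{-\sqrt2|s|})$ for some $m$. If $R\in\mathcal P$ and
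$\int Rg'=0$, then
\[
\psi(s)=g'(s)\int_0^sg'(t)^{-2}\Big(\int_{-\infty}^tRg'\Big)\,dt
\]
belongs to $\mathcal P$ and solves $\psi''+f'(g)\psi=R$.

Write $X=p+\ve s\,\nu(p)$ with $p\in S$. The parallel hypersurface at distance
$z$ has metric $(I+zA)^2$, Laplacian $\Delta_z$, and mean curvature
$H^z=\operatorname{tr}(A(I+zA)^{-1})$. We have
\[
\ve^2\Delta=\pp_s^2+\ve H^{\ve s}\pp_s+\ve^2\Delta_{\ve s}.
\]
In the Taylor expansion of this operator, the coefficient of $\ve^j$ is
polynomial in $s$ and raises weights by $j$.

Insert $\tilde U=g(s)+\sum_{j=2}^K\ve^j\psi_j(p,s)$ in \eqref{ace}. The
coefficient of $\ve$ is $Hg'$. For $j\ge2$, the coefficient of $\ve^j$ is
$\psi_j''+f'(g)\psi_j+R_j$, where $R_j$ involves only the $\psi_i$ with $i<j$. By
induction, $R_j$ is a finite sum of functions of weight $j$ multiplied by
elements of $\mathcal P$. We put $P_j=\int R_jg'/\int g'^2$ and solve
$\psi_j''+f'(g)\psi_j=P_jg'-R_j$. Since $R_2=-|A|^2sg'$, we have $P_2=0$.

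Now let $\chi_0=\chi(\sqrt\eta\,|s|)$ and
$U_S=\chi_0\tilde U-(1-\chi_0)\operatorname{sgn}s$. The errors due to $\chi_0$
are $O(e^{-1/\sqrt\eta})$, so Taylor's formula gives
\begin{equation}\label{resid}
\ve^2\Delta U_S+f(U_S)=\chi_0\,\ve H_\ve(p)g'(s)+O(\eta^{K+1}).
\end{equation}
For some $m\ge2$ we have $|\tilde U-g|\le C\eta^2(1+|s|)^m|g'|$. Hence
$|U_S|\le1$ for $|s|\le\eta^{-1/m}$, while $1-|U_S|=O(e^{-|s|})$ elsewhere. This
gives (a).

For (b), add $k\delta$ to $U_S$, with $k=1$ or $2$. The right side of
\eqref{resid} then changes by $k\delta f'(U_S)+O(\eta^{K+1})$. For $|s|\ge s_0$,
a fixed constant, we have $f'(U_S)\le-1$, and this term dominates the errors. For
$|s|\le s_0$ the term $\ve H_\ve g'\le-c\eta^{K-1}$ dominates. Subsolutions are
treated in the same way.

For (c), keep $X$ fixed. While $X$ is in the layer, $\pp_ts=-W/\ve$ and
$|\pp_tp|\le CW$. The $t$-derivative of a function of weight $j$, evaluated at
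$p$, is $O(W\jx^{-j-1})$. Therefore
\[
\pp_t\tilde U=\frac W\ve|g'(s)|\big[1+O(\eta^2(1+|s|)^m)\big].
\]
Thus $\pp_tU_{S_t}\ge0$ for $|s|\le\eta^{-1/m}$, and elsewhere
$|\pp_tU_{S_t}|\le Ce^{-|s|}|\pp_ts|$. Since $s$ is monotone in $t$, the total
decrease of $U_{S_t}(X)$ is at most $C\exp(-\eta^{-1/m})\le\delta/4$.
\end{proof}

\section{Linear theory for the Jacobi operator}

On the cylinder $\cC\times\R$ we put $\ell=(\rho^2+y^2)^{1/2}$ and
$L=J_\cC+\pp_y^2$. Let $\omega$ be a product of powers of $\rho$ and $\ell$. We
write $w\in\cS[\omega]$ if
\begin{equation}\label{class}
\rho^i\ell^j|\nabla^i\pp_y^jw|\le C_{ij}\,\omega\quad\text{for all }i,j\ge0,
\end{equation}
where $\nabla$ is the derivative along $\cC$. The same notation, without $y$, is
used on $\cC$ and on $\Sigma_\pm$. All solution operators in this section are
linear and continuous for these families of norms.

\subsection{Positive supersolutions}

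\begin{lemma}\label{super}
Let $S$ be a properly embedded minimal hypersurface with a Jacobi field
$\psi>0$. Let $\phi>0$ be defined outside a compact set, with $J\phi<0$ and
$\phi/\psi\to0$ at infinity. Then there is $\Phi>0$ on $S$ with $J\Phi<0$
everywhere and $\Phi=\phi$ outside a compact set.
\end{lemma}

\begin{proof}
Let $\Theta$ be smooth, concave and nondecreasing, with $\Theta(t)=t$ near $0$
and $\Theta$ constant for $t\ge t_0$. If $t_0$ is small, then
$\Phi_0=\psi\,\Theta(\phi/\psi)$ extends to $S$ as a constant multiple of $\psi$,
and
\[
J\Phi_0=\Theta'J\phi+\psi\,\Theta''|\nabla(\phi/\psi)|^2\le0 .
\]
The inequality is strict outside a compact set $Z$. Since $\psi>0$, we can solve
$J\xi=-1$ in a bounded domain containing $Z$. Cut $\xi$ off outside a
neighborhood of $Z$, and add a small positive multiple of it to $\Phi_0$.
\end{proof}

\subsection{The leaves and the cone}

\begin{lemma}\label{leaf}
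Let $\gamma<b<\bar\gamma$. There is $\Phi_b>0$ on $\Sigma_\pm$, equal to
$\rho^{-b}\vp$ outside a compact set, with $J_\pm\Phi_b\le-c\rho^{-b-2}$.
Moreover $J_\pm:\cS[\rho^{-b}]\to\cS[\rho^{-b-2}]$ is an isomorphism.
\end{lemma}

\begin{proof}
By \eqref{HS}, the Jacobi field $\psi=|x\cdot\nu|$ is comparable to
$\rho^{-\gamma}$, and $J_\pm$ is asymptotic to $J_\cC$. So $\Phi_b$ is given by
\eqref{ind} and Lemma~\ref{super}. Surjectivity follows by solving Dirichlet
problems on an exhaustion, with $\Phi_b$ as a barrier, and by Schauder estimates.
Injectivity follows from the maximum principle for $w\,\n\cdot\nu/\psi$, which
tends to $0$ at infinity.
\end{proof}

\begin{lemma}\label{cone}
Let $a<a'$ and $E\in\cS[\rho^{a-2}]$ on $\cC\cap\{\rho\ge1\}$. There is
$w\in\cS[\rho^{a'}]$ with $J_\cC w=E$ for $\rho\ge2$.
\end{lemma}

\begin{proof}
Choose $a''\in(a,a')$ which is not the degree of a homogeneous Jacobi field, and
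put $t=\log\rho$. By the Fourier transform in $t$ and separation of variables on
$\Lambda$, the operator $\rho^{2-a''}J_\cC\,\rho^{a''}$ is an isomorphism from
$H^{k+2}(\R\times\Lambda)$ to $H^k(\R\times\Lambda)$ for every $k$. The function
$\rho^{2-a''}(1-\chi(\rho))E$ lies in every $H^k$, and Sobolev's inequality
finishes the proof.
\end{proof}

\subsection{The cylinder}
The growth rates needed below are too large for the maximum principle. We apply
it instead to the $y$-derivative of the solution.

\begin{lemma}\label{cyl}
Let $\gamma<b\le(\gamma+\bar\gamma)/2$, $0<a\le1$ and $a'>a$. For every
$E\in\cS[\rho^{-b-2}\ell^a]$ on $(\cC\times\R)\cap\{\rho\ge1\}$ there is
$w\in\cS[\rho^{-b}\ell^{a'}]$ with $Lw=E$ for $\rho\ge2$.
\end{lemma}

\begin{proof}
Put $e=a-1\in(-1,0]$. A computation gives
\[
L(\rho^{-b}\ell^e\vp)=\rho^{-b}\ell^e\vp
\Big[-\frac{(b-\gamma)(\bar\gamma-b)}{\rho^2}+\frac{e(e+n-2-2b)}{\ell^2}\Big]
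\le-c\rho^{-b-2}\ell^e,
\]
because $2b\le n-3$. By exhaustion we find $v$ with $Lv=\pp_yE$, $v=0$ on
$\{\rho=1\}$, and $|v|\le C\rho^{-b}\ell^e$.

We claim that $v_j=\pp_y^jv$ satisfies $|v_j|\le C_j\rho^{-b}\ell^{e-j}$. Assume
this for some $j$. Since $Lv_j=\pp_y^{j+1}E$ and $v_j=0$ on $\{\rho=1\}$, Schauder
estimates on balls of radius comparable to $\rho$ bound all derivatives of $v_j$
of order $i$ by $C\rho^{-b-i}\ell^{e-j}$. This proves the claim for $j+1$ where
$\rho\ge|y|/4$.

Given $|y_0|\ge4$, put $\xi(y)=\chi(4|y-y_0|/|y_0|)$. For $1\le\rho\le|y_0|$,
\[
L(\xi v_{j+1})=\xi\,\pp_y^{j+2}E+2\xi'\pp_y^2v_j+\xi''\pp_yv_j
=O(\rho^{-b-2}|y_0|^{e-j-1}).
\]
On the boundary of $\{1<\rho<|y_0|,\ |y-y_0|<|y_0|/2\}$ we have
$|\xi v_{j+1}|\le C\rho^{-b}|y_0|^{e-j-1}$. Comparison with $\rho^{-b}\vp$ gives
the same bound inside, and the claim follows. Thus $v\in\cS[\rho^{-b}\ell^{a-1}]$.

Since $a>0$, the function $w_1=\int_0^yv$ belongs to $\cS[\rho^{-b}\ell^a]$, and
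\[
Lw_1=E-E(\cdot,0)+\pp_yv(\cdot,0).
\]
By Lemma~\ref{cone}, the last two terms are cancelled by adding a function
independent of $y$ in $\cS[\rho^{a'-b}]\subset\cS[\rho^{-b}\ell^{a'}]$.
\end{proof}

\section{The approximate graph}

Everything in this section takes place in a neighborhood of infinity, which we
shrink finitely many times without comment.

\subsection{The model hypersurface}
Let $\la=|y|^\theta$, and let $\Sigma_y=\la\Sigma_\pm$ for $\pm y>0$. We extend
$\rho$ and $\n$ to these leaves with degrees of homogeneity $1$ and $0$. For
$\rho\ge A_0\la$, the leaf $\Sigma_y$ is the graph over $\cC$ of
$y\rho^{-\gamma}\vp+k$, where $k(p,y)=\la k_\pm(p/\la)$.

Let $M\subset\R^N$ be the hypersurface whose slice at height $y$ is $\Sigma_y$
where $\rho\le|y|$, and is the graph of
\[
h_M=y\rho^{-\gamma}\vp+\chi(\rho/|y|)\,k
\]
where $\rho\ge A_0\la$. On $M$ the function $\rho$ is comparable to $|x|$, and
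\begin{equation}\label{rl}
c\,\ell^\theta\le\rho\le\ell,\qquad\ell=(\rho^2+y^2)^{1/2}.
\end{equation}

We use \emph{inner coordinates} $(q,y)\in\Sigma_\pm\times\R$, with $x=\la q$, for
$\rho\le|y|$. We use \emph{outer coordinates} $(p,y)\in\cC\times\R$ for
$\rho\ge A_0\la$. The class $\cS[\omega]$ on $M$ is defined by \eqref{class}, with
$\nabla$ the derivative along slices. On the overlap, the two versions of
$y\pp_y$ differ by $\theta\rho\pp_\rho$, so they define the same class. By
\eqref{HS},
\begin{equation}\label{hM}
h_M\in\cS[\ell\rho^{-\gamma}],\qquad
\chi(\rho/|y|)\,k\in\cS[\ell^{1+\kappa/2}\rho^{-\gamma-\kappa}].
\end{equation}
For a function $w$ on $M$ we put $M[w]=\{X+w\n\}$, where $\n$ is horizontal. We
regard $H_\ve[w]$, the value of $H_\ve$ on $M[w]$, as a function on $M$, and we
write $H[w]=H_0[w]$.

For $b=\gamma+\sigma$ and $b=\gamma+2\sigma$, let $\phi_b=\la^{-b}\Phi_b(q)$ in
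inner coordinates and $\phi_b=\rho^{-b}\vp$ for $\rho\ge|y|$. Then
$\phi_b\in\cS[\rho^{-b}]$ and $\phi_b\ge c\rho^{-b}$. We fix $A\ge A_0$ so large
that, for $\rho\ge A\la$, we have $\phi_b=\rho^{-b}\vp$ and
$\pp_yh_M\ge\frac12\rho^{-\gamma}\vp$, and $h_M/\rho$ is small.

\subsection{The operator in local coordinates}
Fix a point of $M$, with values $\rho_*,\ell_*,y_*$, and put
$\tau=\rho_*/\ell_*$. Take coordinates $\xi$ along the slice at scale $\rho_*$,
and let $\tilde y=(y-y_*)/\ell_*$. A function belongs to $\cS[\omega]$ exactly
when all its derivatives in $(\xi,\tilde y)$ are $O(\omega)$.

In inner coordinates, after a translation and a dilation by $1/\rho_*$, the
hypersurface $M[w]$ is parametrized by
\[
\big(Z(\xi,\tilde y)+\tilde w\,\n(\xi),\ \tilde y/\tau\big),\qquad
\tilde w=w/\rho_*,
\]
where $Z$ has bounded derivatives. Each derivative with respect to the last
coordinate is $\tau\pp_{\tilde y}$. Hence
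\begin{equation}\label{local}
\rho_*H_\ve[w]=\cF_0+(\ve/\rho_*)^2\cF_1 .
\end{equation}
Here $\cF_0$ and $\cF_1$ are smooth functions of $\xi$, $\tilde y$, $\tau$ and the
quantities $\pp_\xi^i(\tau\pp_{\tilde y})^j\tilde w$ with $i+j\le K+1$, and
$\cF_1$ also depends on $\ve/\rho_*$. Their derivatives are uniformly bounded as
long as these quantities are small. Setting $\tau=0$ turns $\cF_0$ into the
rescaled mean curvature of the slice. The linearization of the mean curvature of
the slice at $w=0$ is $-J_y$, where $J_y=\la^{-2}J_\pm$.

For $\rho\ge A\la$, formula \eqref{local} holds in outer coordinates as well.
There $Z$ parametrizes the cone, and $\tilde w$ is replaced by
$\tilde h=(h_M+w)/\rho_*$. In this case $\cF_0$ vanishes at $\tilde h=0$, and the
linearization of the mean curvature there is $-L$.

\begin{lemma}\label{lin}
Let $w,w'\in\cS[\rho\ell^{-3\sigma}]$ and $w'\in\cS[\omega]$. Modulo
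$\cS[\omega\rho^{-2}\ell^{-2\sigma}]$,
\[
H_\ve[w+w']-H_\ve[w]=
\begin{cases}-J_yw'&\text{for }\rho\le2\ell^{7/8},\\
-Lw'&\text{for }\rho\ge\ell^{5/8}.\end{cases}
\]
\end{lemma}

\begin{proof}
Apply the mean value theorem to \eqref{local}. In the first region
$\tau\le2\ell^{-1/8}$. In the second, $h_M/\rho\in\cS[\ell^{-1/4}]$ by \eqref{hM}.
In both, $\ve/\rho\le C\ell^{-\theta}$.
\end{proof}

Let $D$ be the covariant derivative on $M$. We call $w$ \emph{admissible} if
\begin{equation}\label{adm}
\rho^{j-1}|D^jw|+\rho^{\gamma+j}|D^j\pp_yw|\le c_0\quad\text{for }j\le2K .
\end{equation}
Here $\pp_y$ is taken in inner coordinates for $\rho\le2A\la$, and in outer
coordinates otherwise. The small constant $c_0$ is fixed by the next lemma.

\begin{lemma}\label{graph}
Let $r$ be large and let $w$ be admissible for $|x|\ge r/4$. Then $M[w]$ is a
graph of bounded geometry over $\{|x|>r/2\}$, and the vertical component $\nu_y$
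of its normal satisfies
\begin{equation}\label{nuy}
c\rho^{-\gamma}\le-\nu_y\le C\rho^{-\gamma},\qquad
|\nabla^j\nu_y|\le C\rho^{-\gamma-j}\quad(j\le K+1).
\end{equation}
Moreover, for $b=\gamma+\sigma$ and $b=\gamma+2\sigma$,
\begin{equation}\label{mono}
\frac d{dt}\Big|_{t=0}H_\ve[w+t\phi_b]\ge c\rho^{-b-2}.
\end{equation}
The constants do not depend on $r$ or $w$.
\end{lemma}

\begin{proof}
Bounded geometry follows from the parametrizations above. For $\rho\le2A\la$, the
slices of $M[w]$ move with velocity $\la'q+(\pp_yw)\n$. Its normal component is
$\la'q\cdot\nu+O(c_0\rho^{-\gamma})$, and $\la'q\cdot\nu$ is positive and
comparable to $\rho^{-\gamma}$. For $\rho\ge2A\la$ the velocity is
$\pp_y(h_M+w)\nu_\cC$. This gives \eqref{nuy} if $c_0$ is small.

The slices separate $\{|x|>r/2\}$, and a fixed $x$ lies on opposite sides of them
for $y\to+\infty$ and $y\to-\infty$. By \eqref{nuy} it is crossed exactly once, so
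$M[w]$ is a graph.

By \eqref{local}, the left side of \eqref{mono} equals $-J_y\phi_b$ for
$\rho\le\ell^{3/4}$, and $-L\phi_b$ for $\rho\ge\ell^{3/4}$. The error is at most
$(Cc_0+o(1))\rho^{-b-2}$ as $r\to\infty$. Now use Lemma~\ref{leaf} and
\eqref{ind}.
\end{proof}

\subsection{Improvement of the approximation}

\begin{lemma}\label{iter}
Let $\bar w\in\cS[\rho\ell^{-3\sigma}]$, $d\le a\le1-4\sigma$, and let
$\varkappa$ be $1$ or $\ve^2$. For $E\in\varkappa\,\cS[\rho^{-\beta-2}\ell^a]$
there is $w\in\varkappa\,\cS[\rho^{-\beta}\ell^{a+d}]$ such that
\[
E+H_\ve[\bar w+w]-H_\ve[\bar w]\in\varkappa\,\cS[\rho^{-\gamma-2-3\sigma}].
\]
\end{lemma}

\begin{proof}
We omit $\varkappa$, since the correction in each step is linear in the error. It
suffices to find $w\in\cS[\rho^{-\beta}\ell^{a+d}]$ for which the new error lies
in $\cS[\rho^{-\beta-2}\ell^{a-d/16}]$. Indeed, \eqref{rl} gives
$w\in\cS[\rho\ell^{-3\sigma}]$, so the step can be repeated with $\bar w+w$ in
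place of $\bar w$. After finitely many steps the error lies in
$\cS[\rho^{-\beta-2}\ell^d]\subset\cS[\rho^{-\gamma-2-3\sigma}]$.

Let $\chi_t=\chi(\rho/\ell^t)\in\cS[1]$, and split $E=E_1+E_2$ with
$E_1=\chi_{3/4}E$.

\emph{The inner part.} We have $E_1\in\cS[\rho^{-\beta-d-2}\ell^{a+3d/4}]$. Solve
$J_yw_1=E_1$ on each leaf by Lemma~\ref{leaf}, with $b=\beta+d$. In inner
coordinates $J_\pm^{-1}$ commutes with $y\pp_y$. Hence
$w_1\in\cS[\rho^{-\beta-d}\ell^{a+3d/4}]$ for $\rho\le|y|$. The function
$J_y(\chi_{7/8}w_1)-E_1$ is supported where $\rho$ is comparable to $\ell^{7/8}$,
so it lies in $\cS[\rho^{-\beta-2}\ell^{a-d/8}]$.

\emph{The outer part.} In outer coordinates, $E_2$ extends by zero towards the
axis, and $E_2\in\cS[\rho^{-\beta+d-2}\ell^{a-3d/4}]$. Lemma~\ref{cyl}, with
$b=\beta-d$, gives
\[
w_2\in\cS[\rho^{-\beta+d}\ell^{a-3d/4+d/16}],\qquad Lw_2=E_2 .
\]
The function $L((1-\chi_{5/8})w_2)-E_2$ is supported where $\rho$ is comparable to
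$\ell^{5/8}$, so it lies in $\cS[\rho^{-\beta-2}\ell^{a-d/16}]$.

Put $w=\chi_{7/8}w_1+(1-\chi_{5/8})w_2$. Both terms belong to
$\cS[\rho^{-\beta}\ell^{a+d}]$. Apply Lemma~\ref{lin} to one term and then to the
other. The remaining errors lie in $\cS[\rho^{-\beta-2}\ell^{a+d-2\sigma}]$, and
$d-2\sigma\le-d/16$.
\end{proof}

\begin{proposition}\label{approx}
There are functions $w_\ve\in\cS[\rho\ell^{-3\sigma}]$, $0\le\ve\le\bar\ve$, with
$w_0$ independent of $\bar\ve$, such that
\begin{gather}
w_\ve-w_0\in\ve^2\cS[\rho^{-3\sigma}],\label{w1}\\
H[w_0]\in\cS[\rho^{-\gamma-2-3\sigma}],\qquad
H_\ve[w_\ve]-H[w_0]\in\ve^2\cS[\rho^{-\gamma-2-3\sigma}].\label{w2}
\end{gather}
For $w=w_\ve$, the left side of \eqref{adm} tends to $0$ at infinity, uniformly
in $\ve$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\ve=0$.} We claim that
$H[0]\in\cS[\rho^{-\gamma-2}\ell^{1-8\sigma}]$.

For $\rho\le2A\la$ the slices of $M$ are minimal, so \eqref{local} gives
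$H[0]\in\cS[\tau/\rho]=\cS[\ell^{-1}]$. This suffices, because there
$\rho^{-\gamma-2}\ell$ is comparable to $\ell^{-\theta}$.

For $\rho\ge A\la$, \eqref{local} shows that $H[0]$ is the sum of three terms.
\begin{itemize}
\item The first is $-\pp_y^2h_M$. By \eqref{hM} it lies in
$\cS[\ell^{-1+\kappa/2}\rho^{-\gamma-\kappa}]
\subset\cS[\rho^{-\gamma-2}\ell^{1-\kappa/2}]$.
\item The second is quadratic in $h_M/\rho$ and carries a factor $\tau$. It lies
in $\cS[\ell\rho^{-2-2\gamma}]\subset\cS[\rho^{-\gamma-2}\ell^{1/2}]$.
\item The third is the mean curvature of the slice. It vanishes for $\rho\le|y|$.
Elsewhere $\rho$ is comparable to $\ell$, and it equals
$-J_\cC(\chi(\rho/|y|)k)$ plus a quadratic term. These obey the two preceding
bounds.
\end{itemize}
Since $\kappa=16\sigma$, the claim follows. In particular
$H[0]\in\cS[\rho^{-\beta-2}\ell^{1-4\sigma}]$. Lemma~\ref{iter}, with $\bar w=0$
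and $E=H[0]$, gives $w_0\in\cS[\rho^{-\beta}\ell^{1-3\sigma}]$ satisfying the
first part of \eqref{w2}.

\emph{Step 2: a correction independent of $y$.} Denote by $H_\ve\{h\}$ the value
of $H_\ve$ on the normal graph of $h$ over $\cC\times\R$. We have
$H_\ve\{0\}\in\ve^2\cS[\rho^{-3}]$.

Suppose that $h\in\ve^2\cS[\rho^{-1/2}]$ is independent of $y$, and that
$H_\ve\{h\}\in\ve^2\cS[\rho^{a-2}]$ with $a\le-1$. Lemma~\ref{cone} gives
$h'\in\ve^2\cS[\rho^{a+1/2}]$ with $J_\cC h'=H_\ve\{h\}$. The relative error in
replacing the linearization by $-J_\cC$ is $O(\rho^{-3/2})$, so
$H_\ve\{h+h'\}\in\ve^2\cS[\rho^{a-3}]$. After finitely many steps we obtain
\[
h_\ve\in\ve^2\cS[\rho^{-1/2}],\qquad H_\ve\{h_\ve\}\in\ve^2\cS[\rho^{-\gamma-3}].
\]

\emph{Step 3: $\ve>0$.} Let $\zeta=1-\chi(\rho/(A\la))$ and
$\bar w=w_0+\zeta h_\ve$. We claim that
\[
E:=H_\ve[\bar w]-H[w_0]\in\ve^2\cS[\ell\rho^{-\gamma-7/2}].
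\]
By \eqref{local}, $E\in\ve^2\cS[\rho^{-5/2}]$, which suffices for $\rho\le2A\la$.
Elsewhere $E=H_\ve\{h+h_\ve\}-H\{h\}$, with $h=h_M+w_0\in\cS[\ell\rho^{-\gamma}]$.
At $h=0$ this expression equals $H_\ve\{h_\ve\}$. By \eqref{local}, its
derivatives with respect to the rescaled jet of $h$ are $O(\ve^2\rho^{-5/2})$.
The claim follows.

By \eqref{rl}, $E\in\ve^2\cS[\rho^{-\beta-2}\ell^{1-\theta}]$. Lemma~\ref{iter}
gives $w\in\ve^2\cS[\rho^{-\beta}\ell^{1-\theta+d}]\subset\ve^2\cS[\rho^{-3\sigma}]$.
Then $w_\ve=\bar w+w$ satisfies \eqref{w1} and \eqref{w2}.

Finally, $w_\ve-\zeta h_\ve\in\cS[\rho^{-\beta}\ell^{1-3\sigma}]$. The derivative
$\pp_y(\zeta h_\ve)$ vanishes for $\rho\ge2A\la$, and lies in
$\cS[\rho^{-\gamma-3/2}]$ elsewhere. This proves the last assertion.
\end{proof}

\section{The nonlinear problem}

\subsection{Exterior barriers}
In this section $0<\ve\le\bar\ve$, $b=\gamma+2\sigma$ and $\phi=\phi_b$. For
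$r\ge r_0$ put $\mu(r)=c_1r^{1+b}$. We take $c_1$ small and then $r_0$ large.

For $|t|\le\mu(r)$, the function $w_\ve+t\phi$ is admissible in $\{|x|\ge r/4\}$.
To see this, note that $\pp_y\phi=0$ for $\rho\ge2A\la$, and that $\ell$ is
comparable to $\rho^{1+\gamma}$ elsewhere. By \eqref{mono} and \eqref{w2}, the
graphs
\[
S_r^\pm=M[w_\ve\pm\mu(r)\phi]
\]
satisfy $\pm\ve H_\ve\ge c\ve\rho^{-b-2}\ge\eta^{K-1}$. Let $U_r^\pm$ and $U$ be
the functions given by Lemma~\ref{fermi} for $S_r^\pm$ and $M[w_\ve]$. For $k=1,2$
the functions $U_r^\pm\pm k\delta$ are strict super- and subsolutions in
$\{|x|\ge r\}$.

\subsection{The Dirichlet problem}
For $R\ge2r_0$ we define, on $\{|x|=R\}$,
\[
g_R(x,y)=\max\Big\{-1,\ \inf_{t\ge0}U(x,y+t)\Big\}.
\]
This function is Lipschitz, is nondecreasing in $y$, and equals $\pm1$ for large
$\pm y$. By \eqref{nuy}, Lemma~\ref{fermi}(c) applies to the downward translations
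of $M[w_\ve]$, so $|g_R-U|\le\delta/4$. It also applies to the family
$M[w_\ve+t\phi]$. Hence
\begin{equation}\label{bdry}
U_r^--\delta<g_R<U_r^++\delta\quad\text{on }\{|x|=R\},\qquad r_0\le r\le R .
\end{equation}

Let $v=v_{\ve,R}$ minimize \eqref{energy} in $B_R\times\R$ with boundary values
$g_R$. The infimum is finite, and it is attained by a function with $|v|\le1$
which is continuous up to the boundary.

For $t>0$, let $v^t(x,y)=v(x,y+t)$. The boundary values of $v$ and $v^t$ are
ordered, and the energies of $\min\{v,v^t\}$ and $\max\{v,v^t\}$ add up to those
of $v$ and $v^t$. So $\min\{v,v^t\}$ is also a minimizer, and hence a solution. By
the strong maximum principle it equals $v$ or $v^t$, and the boundary values
exclude $v^t$. Thus $v$ is nondecreasing in $y$. Since its energy is finite,
$v\to\pm1$ as $y\to\pm\infty$, uniformly by Dini's theorem. It follows that
$\pp_yv>0$ in the interior.

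\begin{lemma}\label{slide}
Let $V=U_S+k\delta$, $k\in\{1,2\}$, be a strict supersolution for
$r\le|x|\le R$, with $g_R<V$ on $\{|x|=R\}$. Let $t_0\ge0$. If
$v(x,y-t_0)\le V(x,y)$ on $\{|x|=r\}$, then the same holds for $r\le|x|\le R$. If
$r=0$, no condition on $\{|x|=r\}$ is needed.
\end{lemma}

\begin{proof}
We have $V\ge-1+\frac34\delta$ everywhere, and $V=\pm1+k\delta$ for large $\pm y$.
So $v(x,y-t)\le V(x,y)$ for large $t$. Let $t_*\ge t_0$ be the least such $t$. If
$t_*>t_0$, equality holds at some point. It cannot hold on the boundary, by the
hypotheses and the monotonicity of $v$. It cannot hold inside, because $V$ is a
strict supersolution.
\end{proof}

\subsection{The a priori estimate}
We have no barrier near the origin. The next result shows that none is needed.

\begin{proposition}\label{apriori}
There are $r_1$ and $R_1$ such that, for $0<\ve\le\bar\ve$ and $R\ge R_1$,
\begin{equation}\label{trap}
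U^-_{r_1}-2\delta\le v_{\ve,R}\le U^+_{r_1}+2\delta\quad\text{for }r_1\le|x|\le R .
\end{equation}
\end{proposition}

\begin{proof}
We prove the upper bound. The lower one follows by reversing the signs of $v$,
$y$ and $\nu_\cC$. Let $m=m(\ve,R)$ be the least $t\ge0$ such that
$v(x,y-t)\le U^+_{r_0}+\delta$ on $\{|x|=r_0\}$. By Lemma~\ref{slide},
\begin{equation}\label{first}
v(x,y-m)\le U^+_{r_0}(x,y)+\delta\quad\text{for }r_0\le|x|\le R .
\end{equation}

\emph{Step 1.} We claim that there is $c_2>0$ such that, if $2r_0\le r<R$ and
$0\le T\le\min\{m,c_2r^{1+\gamma}\}$, then
\begin{equation}\label{second}
v(x,y-m+T)\le U^+_r(x,y)+2\delta\quad\text{for }r\le|x|\le R .
\end{equation}
For $0\le t\le1$, let $S_t$ be the graph
\[
M\big[w_\ve+((1-t)\mu(r_0)+t\mu(r))\phi\big],
\]
translated downwards by $(1-t)T$. Near $\{|x|=r\}$ its normal speed is
\[
W=(\mu(r)-\mu(r_0))\,\phi\,\n\cdot\nu+T\nu_y\ge(c\,c_1-Cc_2)\,r,
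\]
by \eqref{nuy}, and $|\nabla^jW|\le Cr^{1-j}$. If $c_2$ is small,
Lemma~\ref{fermi}(c) gives $U_{r_0}^+(x,y+T)\le U_r^+(x,y)+\delta/4$ on
$\{|x|=r\}$. With \eqref{first}, this proves \eqref{second} on $\{|x|=r\}$.
Lemma~\ref{slide}, with $t_0=m-T$, proves the claim.

\emph{Step 2.} We claim that $m$ is bounded for large $R$, uniformly in $\ve$.
Otherwise there are $\ve_i\le\bar\ve$ and $R_i\to\infty$ with $m_i\to\infty$.
Choose $\varrho_i\to\infty$ such that $\varrho_i=o(R_i)$ and
$T_i:=c_2\varrho_i^{1+\gamma}\le m_i$. The functions
\[
\hat v_i(x,y)=v_{\ve_i,R_i}(\varrho_ix,\varrho_iy-m_i)
\]
are minimizers with parameter $\ve_i/\varrho_i\to0$. Let $G$ be the limit set given
by (F1). We make three observations.

First, $\varrho_i^{-1}S_{r_0}^+$ converges to $\cC\times\R$ away from the axis. So
\eqref{first} gives $G\subset\Omega_-\times\R$.

Second, apply \eqref{second} with $r=\varrho_i$ and $T=T_i$. For bounded $y$,
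consider the slice of $S^+_{\varrho_i}$ at height $\varrho_iy-T_i$, dilated by
$1/\varrho_i$. It converges to the leaf $\Sigma_{-c_2}$ displaced by a function
which equals $c_1\rho^{-b}\vp$ far from the origin. There the limit is the graph
of
\[
-c_2\rho^{-\gamma}\vp+O(\rho^{-\gamma-2\sigma})<0 .
\]
Hence the points of $\cC\times\R$ with $|x|$ large do not belong to $\overline G$.

Third, since $m_i>0$, equality holds in \eqref{first} at a point $(x_i,y_i)$ with
$|x_i|=r_0$. There is $Y$, independent of $i$, such that $U^+_{r_0}=1$ for
$|x|=r_0$ and $y\ge Y$. Thus $y_i\le Y$, and by monotonicity
\[
v_{\ve_i,R_i}(x_i,Y-m_i)\ge-1+c\,\ve_i^K .
\]
If $0\notin\overline G$, then (F1) and (F3) bound the left side by
$-1+Ce^{-c\varrho_i/\ve_i}$. This is impossible for large $i$. So $0\in\pp G$.

By (F2), the first and third observations imply $\cC\times\R\subset\pp G$. This
contradicts the second, and the claim is proved.

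\emph{Step 3.} Choose $r_1\ge2r_0$ such that $c_2r_1^{1+\gamma}$ exceeds the bound
for $m$, and take $T=m$ in \eqref{second}.
\end{proof}

Letting $R\to\infty$ along a sequence, we obtain an entire solution $v_\ve$ of
\eqref{ace}. It is a global minimizer, is nondecreasing in $y$, and satisfies
\eqref{trap} for $|x|\ge r_1$. By \eqref{trap} it is not independent of $y$. The
strong maximum principle therefore gives $|v_\ve|<1$ and $\pp_yv_\ve>0$.

\begin{lemma}\label{axis}
For each $r$ there is $Y$ such that $\pm v_\ve\ge\frac34$ for $|x|\le r$,
$\pm y\ge Y$ and $0<\ve\le\bar\ve$.
\end{lemma}

\begin{proof}
Suppose that $v_{\ve_i}(x_i,y_i)<\frac34$ with $|x_i|\le r$ and $y_i\to+\infty$.
Rescale about $(0,y_i)$ by the factor $y_i^{\theta/2}$. The distance from
$(0,y_i)$ to $S^-_{r_1}$ is at least $cy_i^\theta$. So by \eqref{trap} the rescaled
functions converge to $1$ off the axis. By (F1) they converge to $1$ uniformly
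near the origin, a contradiction. The other sign is the same.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{main}}

For $\ve\in(k-1,k]$, $k=1,2,\dots$, we let $v_\ve$ be the solution constructed
with $\bar\ve=k$. Recall that $w_0$ does not depend on this choice.

\subsection{The minimal graph}
Apply (F1) to $v_\ve$ along a sequence $\ve\to0$. By monotonicity, the limit set
is the epigraph of a function $F:\R^n\to[-\infty,\infty]$. By Lemma~\ref{axis}, $F$
is locally bounded. A locally bounded function whose epigraph has locally least
perimeter is a smooth solution of \eqref{mse} \cite[Chapter~14]{Gi}. Let $\Gamma$
be the graph of $F$.

By \eqref{trap} and \eqref{w1}, $\Gamma$ lies between the graphs
$M[w_0\pm\mu(r_1)\phi_{\gamma+2\sigma}]$ for $|x|\ge r_1$. In particular its tangent
cone at infinity is $\cC\times\R$.

At the scale $\rho$, these two graphs approach each other as $\rho\to\infty$. De
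Giorgi's regularity theorem therefore gives $\Gamma=M[w_0+w_\Gamma]$ outside a
compact set, with $w_\Gamma$ small in all scale-invariant norms. The function
$w_\Gamma$ solves a linear elliptic equation with right side $H[w_0]$. By
\eqref{w2} and Schauder estimates,
\begin{equation}\label{wG}
|D^jw_\Gamma|\le C_j\rho^{-\gamma-2\sigma-j}.
\end{equation}
Thus $w_0+w_\Gamma$ is admissible near infinity, and \eqref{nuy} holds on $\Gamma$.

\subsection{Behavior at infinity}
Let $t$ be the signed distance to $\Gamma$, positive above it. By \eqref{w1} and
\eqref{wG}, the graphs $S_{r_1}^\pm$ are obtained from $\Gamma$ by displacements of
size $O(\rho^{-3\sigma})$. So \eqref{trap} and Lemma~\ref{fermi}(a) show that
\begin{equation}\label{lim}
v_\ve-\tanh\big(t/(\sqrt2\,\ve)\big)\to0
\end{equation}
as $|x|\to\infty$. For bounded $x$ and $|y|\to\infty$, \eqref{lim} follows from
Lemma~\ref{axis} and (F3). Hence \eqref{lim} holds as $|X|\to\infty$, and it does so
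uniformly for $\ve$ in compact subsets of $(0,\infty)$.

\subsection{Small values of $\ve$}
Extend $\n$ to a transversal vector field on all of $\Gamma$. By \eqref{mono},
\eqref{nuy} and Lemma~\ref{super} with $\psi=-\nu_y$, there is $\Phi>0$ on $\Gamma$,
equal to $\phi_{\gamma+\sigma}$ outside a compact set, such that
\[
J_\Gamma(\Phi\,\n\cdot\nu)\le-c\jx^{-\gamma-2-\sigma}.
\]
Let $\zeta_0$ be a fixed cutoff function, equal to $1$ near infinity and supported
where all the functions above are defined. Put
\[
\Gamma^\pm_\ve=\big\{X+\big(\zeta_0(w_\ve-w_0)\pm\mu\ve^2\Phi\big)\n:\ X\in\Gamma\big\}.
\]
For $\mu=0$ we have $H_\ve=O(\ve^2)$ on compact sets. Near infinity
$H[w_0+w_\Gamma]=0$, so
\begin{multline*}
H_\ve[w_\ve+w_\Gamma]=H_\ve[w_\ve]-H[w_0]\\
+\int_0^1\big(H_\ve'[w_\ve+sw_\Gamma]-H'[w_0+sw_\Gamma]\big)w_\Gamma\,ds,
\end{multline*}
where a prime denotes the linearization. By \eqref{w1}, \eqref{w2}, \eqref{wG} and
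\eqref{local}, this is $O(\ve^2\rho^{-\gamma-2-2\sigma})$.

Consequently, for a fixed large $\mu$ and all $\ve\le\ve_0$, the hypersurfaces
$\Gamma_\ve^\pm$ are entire graphs of bounded geometry on which
\[
\pm\ve H_\ve\ge\ve^3\jx^{-\gamma-2-\sigma}\ge\eta^{K-1}.
\]
Fix such an $\ve$. For large $R$, by \eqref{wG}, the term $\mu\ve^2\Phi$ dominates
$w_\Gamma$ and its derivatives near $\{|x|=R\}$. So Lemma~\ref{fermi}(c) applies to
the families $M[w_\ve+s(w_\Gamma\pm\mu\ve^2\Phi)]$, and gives
\[
U_{\Gamma^-_\ve}-\delta<g_R<U_{\Gamma^+_\ve}+\delta\quad\text{on }\{|x|=R\}.
\]
We use Lemma~\ref{slide} with $r=t_0=0$, and its counterpart for subsolutions.
Letting $R\to\infty$, we find
\[
U_{\Gamma^-_\ve}-\delta\le v_\ve\le U_{\Gamma^+_\ve}+\delta\quad\text{in }\R^N .
\]
The graphs $\Gamma_\ve^\pm$ are obtained from $\Gamma$ by displacements of size
$O(\ve^2)$. Therefore
\begin{equation}\label{close}
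\big|v_\ve-\tanh\big(t/(\sqrt2\,\ve)\big)\big|\le C\ve\quad\text{in }\R^N .
\end{equation}
For $\ve_0\le\ve\le\bar\alpha$ this inequality is trivial.

\subsection{End of the proof}
We may assume that $C\ve_0\le\frac18$ in \eqref{close}. By \eqref{close} for
$\ve\le\ve_0$, and by \eqref{lim} for $\ve_0\le\ve\le\bar\alpha$, we have
$|v_\ve|\ge\frac34$ wherever $|t|\ge C\ve$. Then (F3) gives
$1-|v_\ve|\le Ce^{-|t|/\ve}$.

Let $y_\ve$ be the unique height with $v_\ve(0,y_\ve)=0$. By \eqref{close} and
Lemma~\ref{axis}, $|y_\ve-F(0)|\le C\ve^2$ for $\ve\le\bar\alpha$. Define
\[
u_\alpha(x,y)=v_\alpha(\alpha x,\alpha y+y_\alpha),
\]
and replace $F$ by $F-F(0)$. The two vertical shifts differ by $O(\alpha^2)$, which
preserves the estimates just proved. This gives \eqref{unif}. They also preserve
\eqref{lim}, because $\nu_y\to0$ at infinity. This gives \eqref{asym}.

It remains to compare different values of $\alpha$. Let
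$d_\pm=\operatorname{dist}(0,\Sigma_\pm)$. Since $w_0+w_\Gamma=o(\rho)$,
\[
\operatorname{dist}\big((0,y),\Gamma_\alpha\big)
=(d_\pm+o(1))\,\alpha^{\theta-1}|y|^\theta\quad\text{as }y\to\pm\infty .
\]
Suppose that a rigid motion carries $u_\alpha$ to $\pm u_{\alpha'}$. By
\eqref{asym}, it carries $\Gamma_\alpha$ to within bounded Hausdorff distance of
$\Gamma_{\alpha'}$. Its linear part then preserves $\cC\times\R$, and hence the
singular axis of this cone. It follows that
$(d_++d_-)\alpha^{\theta-1}=(d_++d_-)(\alpha')^{\theta-1}$, so $\alpha=\alpha'$.
This completes the proof of Theorem~\ref{main}. \qed

\end{document}
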